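# The Deligne–Riemann–Roch isomorphism in every dimension: denominators, connections and non-self-adjoint torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For families of compact Kähler manifolds of any dimension and vector bundles of any rank, we construct a functorial holomorphic isometry between the $N$-th power of the determinant of cohomology and the Riemann–Roch intersection bundle. Here $N=12,24,720,\dots$ is the Todd denominator. The isomorphism is flat for the connections induced by any compatible connection on the bundle, unitary or not. It also computes the Cappell–Miller torsion of every bundle with a $(1,1)$-connection. We deduce the denominator of the Eriksson–Freixas isomorphism for smooth families over $\mathbb C$, and a complex-valued arithmetic Riemann–Roch theorem in every dimension.

## 1. Introduction

### 1.1 Previous results

Let $f:X\to S$ be a smooth projective family of relative dimension $n$, let $E$ be a vector bundle on $X$, and put $\lambda(E)=\det Rf_*E$. For $n=1$, Deligne [De] identified $\lambda(E)^{12}$ functorially with a product of intersection bundles, isometrically up to a constant. He asked for such an isomorphism in every dimension, together with its denominator and its norm; see [EF1, Problems 2 and 3].

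Freixas i Montplet and Wentworth [FW1] posed the non-unitary version. They asked for a connection on $\lambda(E)$, defined by non-self-adjoint spectral theory, for which Deligne's isomorphism is flat. Cappell and Miller [CM] had defined a complex-valued torsion in every dimension and conjectured that it behaves like the Quillen metric. In the formulation of [EFW], it should satisfy a Riemann–Roch formula.

The best results known to me are the following.

* **Non-unitary bundles on curves.** Flat line bundles are treated in [FW1, FW2], including an arithmetic Riemann–Roch theorem in $\mathbb C/\pi i\mathbb Z$. Irreducible flat bundles of any rank are treated in [EFW].
* **Non-unitary bundles in higher dimension.** Liu and Yu [LY] computed the dependence of the torsion on the Kähler metric.
* **Functorial isomorphisms.** Eriksson and Freixas i Montplet [EF2] constructed in every dimension a canonical isomorphism of $\mathbb Q$-line bundles $\Psi:\lambda(E)\to\langle\mathrm{ch}(E)\mathrm{Td}(T_f)\rangle$. They work with rational coefficients and defer the metric theory to later work. Rössler [Ro] has an Adams–Riemann–Roch variant with explicit denominators.
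* **Isomorphism classes.** Here one has the arithmetic Riemann–Roch theorem [GS], and Pappas's integral Riemann–Roch theorem [Pa] for algebraic families in characteristic zero.

### 1.2 New results

Write $e(x)=\exp(2\pi ix)$. Fix $n,r\ge1$ and put
$$N=\prod_{p\text{ prime}}p^{\lfloor (n+1)/(p-1)\rfloor},\qquad P(E,T)=N\cdot\big(\mathrm{ch}(E)\,\mathrm{Td}(T)\big)_{n+1}.$$
Then $P$ is an integral polynomial in Chern classes. Already for line bundles, no smaller multiple is integral (Lemma 2.3).

A *family* consists of a proper holomorphic submersion $X\to S$ of complex manifolds with $n$-dimensional fibres, a closed real $(1,1)$-form positive on the fibres, and a Hermitian holomorphic bundle $(E,h)$ of rank $r$. It is *projective* if, locally over $S$, it has a relatively ample line bundle. We give $\lambda(E)$ the Quillen metric. Section 2 constructs a Hermitian holomorphic line bundle $\langle P(E)\rangle$ representing $\int_{X/S}P(E,T_{X/S})$. For projective families it is the Deligne–Elkik intersection bundle with its metric.

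**Theorem A.** *Every family carries a holomorphic isometry*
$$\Phi:\lambda(E)^{N}\longrightarrow\langle P(E)\rangle,$$
*compatible with isomorphisms and base change. For projective families, $\Phi$ does not depend on the metrics.*

**Theorem B.** *For smooth projective morphisms of schemes of finite type over $\mathbb C$, the isomorphism $\Phi$ is algebraic, and $\Psi^N=c\,\Phi$ with $c$ locally constant. Hence $\Psi$ has locally constant norm, and $\Psi^N$ is induced by an isomorphism of line bundles compatible with base change.*

Now let $\nabla^E$ be any smooth connection on $E$ with $(0,1)$-part $\bar\partial$. Write $\nabla^E=\nabla^h+\theta$, where $\nabla^h$ is the Chern connection. Sections 3 and 5 define a *spectral connection* $\nabla^{\rm sp}$ on $\lambda(E)$ from the non-self-adjoint Dirac operators of $\nabla^E$. As in [EFW] for curves, the *intersection connection* on $\langle P(E)\rangle$ is
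$$\nabla^{\rm int}=\nabla^{\rm Chern}-2\pi i\int_{X/S}\widetilde P(\nabla^h,\nabla^E).\tag{1}$$
Here $\widetilde P(\nabla^h,\nabla^E)=\int_0^1\iota_{\partial_w}P(\nabla^h+w\theta)\,dw$, with $\nabla^h+w\theta$ viewed as a connection over $[0,1]\times X$.

**Theorem C.** *For every family and every such $\nabla^E$, the isomorphism $\Phi$ is flat for the spectral and intersection connections. For algebraic families, so is $\Psi$.*

Next let $X$ be a compact Kähler $n$-fold. Let $E,F$ be holomorphic bundles with a smooth nondegenerate sesquilinear pairing $b:E\times F\to\mathbb C$. Giving $(F,b)$ is equivalent to giving a compatible connection on $E$ with curvature of type $(1,1)$, since its $(1,0)$-part makes $\overline E{}^\vee$ holomorphic. All flat bundles are examples.

Let $\delta$ be the adjoint of $\bar\partial_F$ under the $L^2$ pairing defined by $b$. Let $\Box^q$ be $\bar\partial_E\delta+\delta\bar\partial_E$ on $A^{0,q}(E)$. Choose $a>0$ that is not the real part of an eigenvalue. The generalized eigenspaces of real part less than $a$ form a finite-dimensional complex computing $H^*(X,E)$, and similarly for $F$. The $L^2$ pairing of these complexes gives a pairing $(\,,)_a$ of $\lambda(E)$ with $\lambda(F)$. The *Cappell–Miller torsion*, written as a pairing and taken up to sign, is
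$$\tau_b(\sigma,\sigma')=(\sigma,\sigma')_a\prod_q\det{}_\zeta(\Box^q_{>a})^{(-1)^qq}.\tag{2}$$
For $F=E$ and $b=h$ it is the Quillen metric.

Choose a metric $h$ on $E$, and identify $F$ with $E$ as a smooth bundle so that $b=h$. Put
$$\alpha=\bar\partial_F-\bar\partial_E,\qquad \boldsymbol\nabla=\nabla^h+z\alpha-w\alpha^*,\qquad \mathcal A=\int_{\Delta\times X}\mathrm{ch}(\boldsymbol\nabla)\,\mathrm{Td}(TX),$$
where $\Delta=\{0\le z\le w\le1\}$ is oriented by $dz\wedge dw$. The side $z=w$ is a path of unitary connections from the Chern connection of $E$ to that of $F$. Along it we have the Bismut–Freed transport $\Pi^\lambda:\lambda(E)\to\lambda(F)$, and the Chern–Simons transport $\Pi^P:\langle P(E)\rangle\to\langle P(F)\rangle$ of Section 2. Define the *complex intersection pairing*
$$\iota_b(u,v)=e(-N\mathcal A)\,(\Pi^Pu,v).$$
Its definition uses only integrals of differential forms.

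**Theorem D.** *For all $\sigma\in\lambda(E)$ and $\sigma'\in\lambda(F)$,*
$$\tau_b(\sigma,\sigma')=\pm\, e(-\mathcal A)\,(\Pi^\lambda\sigma,\sigma')_{\rm Quillen},\tag{3}$$
$$\tau_b(\sigma,\sigma')^N=\iota_b\big(\Phi(\sigma^N),\Phi(\sigma'^N)\big).\tag{4}$$

Finally, let $\mathcal X$ be a regular scheme, flat and projective over $\mathbb Z$ of relative dimension $n$. Give $X=\mathcal X(\mathbb C)$ a conjugation-invariant Kähler metric. Let $E,F$ come from vector bundles $\mathcal E,\mathcal F$ on $\mathcal X$, and let $b$ be any pairing as above. Choose:

* generators $\sigma,\sigma'$ of $\lambda(\mathcal E),\lambda(\mathcal F)$;
* $\mathbb Q$-rational bases $u,v$ of $\langle P(E)\rangle,\langle P(F)\rangle$;
* conjugation-invariant metrics on $E$ and $F$.

Let $\widehat P(\mathcal E)=N\,\widehat{\deg}\big(\widehat{\mathrm{ch}}(\mathcal E)\widehat{\mathrm{Td}}(\mathcal X)\big)$ be the Gillet–Soulé intersection number. In $\mathbb C/\pi i\mathbb Z$, define
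$$\deg^\sharp\lambda=-\log\tau_b(\sigma,\sigma'),\qquad \deg^\sharp P=\widehat P(\mathcal E)+\widehat P(\mathcal F)-\log\frac{\iota_b(u,v)}{\|u\|\,\|v\|}.$$

**Theorem E.** *With $R$ the Gillet–Soulé genus,*
$$N\deg^\sharp\lambda=\deg^\sharp P-N\int_X\mathrm{ch}(E)\,\mathrm{Td}(TX)\,R(TX)\quad\text{in }\mathbb C/\pi i\mathbb Z.$$

**What is not proved.** I do not compute the constant $c$. Thus Deligne's norm problem is solved here only up to a deformation invariant. Likewise, $\Phi$ inherits the compatibility of $\Psi$ with exact sequences only up to locally constant factors. The denominator is obtained for smooth morphisms over $\mathbb C$, not over other rings.

**Method.** The proofs for curves continue analytically from unitary flat bundles within a moduli space. In higher dimension a flat bundle need not deform to a unitary one. We therefore work in the affine space of all connections, where the Dirac operator exists although the Dolbeault complex does not. Lemma 3.2 links this space to the torsion.

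The isomorphism $\Phi$ comes from complex bordism. The use of eta invariants and bordism to cancel holonomy goes back to Witten [Wi], and Freed [Fr] applied holonomy formulas to determinant bundles of curves. Formula (3) is analogous to the comparison in [BK] for the de Rham complex.

## 2. Intersection lines

All data on manifolds with boundary are products near the boundary. A line bundle with connection has curvature $-2\pi i\,c_1$, so its holonomy around $\partial\Sigma$ is $e(\int_\Sigma c_1)$.

### 2.1 Framings

Let $L_0,\dots,L_m$ be Hermitian line bundles with unitary connections $\nabla=(\nabla_j)$ on a compact oriented manifold. Put $\Omega(\nabla)=\prod_jc_1(\nabla_j)$.

A *framing* $\mathfrak f=(s,\nabla')$ consists of smooth sections $s_j$ and unitary connections $\nabla'_j$ such that the sets $U_j=\{|s_j|>1\}$ cover the manifold and $s_j/|s_j|$ is $\nabla'_j$-parallel on $U_j$. Then $\Omega(\nabla')=0$. Put
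$$\mathrm{cs}(\mathfrak f)=\sum_jc_1(\nabla'_0)\cdots c_1(\nabla'_{j-1})\,\tfrac{i}{2\pi}(\nabla_j-\nabla'_j)\,c_1(\nabla_{j+1})\cdots c_1(\nabla_m).$$
For arbitrary connections $\nabla'$, this expression has differential $\Omega(\nabla)-\Omega(\nabla')$.

**Lemma 2.1.**

(a) *In dimension at most $2m+1$, every framing of the boundary extends to the manifold. The boundary may be empty.*

(b) *If $\dim V=2m+2$ and $\mathfrak f$ frames $\partial V$, then $\int_{\partial V}\mathrm{cs}(\mathfrak f)\equiv\int_V\Omega(\nabla)\pmod{\mathbb Z}$.*

(c) *If $\dim W=2m+1$, then $\int_W\mathrm{cs}(\mathfrak f)$ modulo $\mathbb Z$ depends only on $\mathfrak f|_{\partial W}$.*

*Proof.* (a) The bundle $\bigoplus L_j$ has real rank $2m+2$, so a generic extension of $s$ has no zero. Rescale it in the interior so that the $U_j$ cover. Suitable connections exist locally, and the condition on them is convex, so they patch.

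(b) Extend $\nabla'$ over $V$. By Stokes, the difference of the two sides is $\pm\int_V\Omega(\nabla')$. Thicken the $U_j$ along the collar. The form $c_1(\nabla_j')$ represents the relative Chern class of $(L_j,s_j)$ in $H^2(V,U_j;\mathbb Z)$. The product of these classes lies in $H^{2m+2}(V,\partial V;\mathbb Z)$, so the integral is an integer.

(c) For closed $W$, apply (b) to $[0,1]\times W$. In general, apply the closed case to the double of $W$. ∎

For closed $Y$ of dimension $2m$, let $I(Y)$ be the Hermitian line generated by unit symbols $[\mathfrak f]$, subject to
$$[\mathfrak f|_{0\times Y}]=e\Big(\int_{[0,1]\times Y}\mathrm{cs}(\mathfrak f)\Big)[\mathfrak f|_{1\times Y}]$$
for every framing of the cylinder. A bordism $W$ from $Y$ to $Y'$, carrying the bundles and connections, defines an isometry
$$I(W):I(Y)\to I(Y'),\qquad[\mathfrak f|_Y]\mapsto e\Big(\int_W\mathrm{cs}(\mathfrak f)\Big)[\mathfrak f|_{Y'}].$$
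Both constructions are well defined by Lemma 2.1.

For a fibre bundle $Y\to S$, framings exist locally over $S$. The lines $I(Y_s)$ form a line bundle with the unitary connection
$$\nabla[\mathfrak f]=-2\pi i\Big(\int_{Y/S}\mathrm{cs}(\mathfrak f)\Big)[\mathfrak f].$$
Its transport along a path $\gamma$ is $I(\gamma^*Y)$, and its Chern form is $\int_{Y/S}\Omega(\nabla)$. For holomorphic data with Chern connections, this form has type $(1,1)$, so the line bundle is holomorphic.

### 2.2 Deligne pairings

Let $Y\to S$ be smooth and projective of relative dimension $m$. We recall the following from [De, El, Zh]. The Deligne pairing $\langle L_0,\dots,L_m\rangle$ is generated by symbols $\langle\ell\rangle=\langle\ell_0,\dots,\ell_m\rangle$ of meromorphic sections in general position. With $Z_j=\operatorname{div}\ell_0\cdots\operatorname{div}\ell_{j-1}$, its metric is
$$\log\|\langle\ell\rangle\|^2=\sum_j\int_{Z_j/S}\log|\ell_j|^2\,c_1(h_{j+1})\cdots c_1(h_m).\tag{5}$$
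Replacing $h_j$ by $h_j'=e^{-\phi_j}h_j$ decreases (5) by
$$G=\sum_j\int_{Y/S}\phi_j\,c_1(h'_0)\cdots c_1(h'_{j-1})\,c_1(h_{j+1})\cdots c_1(h_m).$$

**Lemma 2.2.** *There is a canonical isometry $\langle L_0,\dots,L_m\rangle\cong I(Y/S)$. It preserves connections and commutes with base change.*

*Proof.* Work locally over $S$. For $H$ sufficiently ample, take $\ell_j=u_j/v_j$, with $u_j$ a section of $L_j\otimes H$ and $v_j$ a section of $H$. Require that the $m+1$ divisors $\{u_jv_j=0\}$ have no common point. Choose an open cover $(O_j)$ with $\overline{O_j}$ disjoint from the $j$-th divisor, and smooth functions $\phi_j$ equal to $\log|\ell_j|^2$ on $O_j$.

For the metrics $h'_j$, every integrand in (5) vanishes. Indeed, a point of $Z_j$ lies in some $O_k$ with $k\ge j$, and there $|\ell_k|_{h'}=1$ and $c_1(h'_k)=0$. Hence $\log\|\langle\ell\rangle\|_h^2=G$.

Put $\nabla_j'=\nabla_j-\frac12(\partial-\bar\partial)\phi_j$ and $s_j=\chi_j\ell_j/|\ell_j|$, where $\chi_j\ge0$ is supported in $O_j$ and $\max_j\chi_j>1$. This is a framing $\mathfrak f$. The connection form of $[\mathfrak f]$ is $\frac12(\partial-\bar\partial)G$, which is also the connection form of $\langle\ell\rangle/\|\langle\ell\rangle\|$. So the isometry
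$$\langle\ell\rangle/\|\langle\ell\rangle\|\longmapsto[\mathfrak f]$$
is parallel.

Apply this to constant families, where both connections are trivial. It shows that the isometry is unchanged when the choices vary over a connected base. Any two choices are linked in this way. For fixed $(u_j,v_j)$, enlarge the $O_j$ and interpolate the $\phi_j$ and $\chi_j$. For fixed $H$, the admissible $(u_j,v_j)$ form a Zariski open subset of a vector space. To pass from $H$ to $H\otimes H'$, multiply $u_j$ and $v_j$ by the same generic section of $H'$. ∎

### 2.3 The Riemann–Roch polynomial

**Lemma 2.3.** *The polynomial $P$ has integer coefficients in the Chern classes, for $T$ of any rank. For $\operatorname{rk}E=1$ and $\operatorname{rk}T=n$, the integer $N$ is the least with this property.*

*Proof.* The integer $\prod_pp^{\lfloor j/(p-1)\rfloor}$ clears the denominators of $\mathrm{Td}_j$ [Hi, §1.7], and $k!$ clears those of $\mathrm{ch}_k$. Integrality follows from $v_p(k!)\le\lfloor k/(p-1)\rfloor$.

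For minimality, expand $\prod_{j\le n}x_j/(1-e^{-x_j})$. The coefficient of $x_1^2x_2\cdots x_n$ has $2$-adic valuation $-(n+1)$. For odd $p\le n+2$, write $n+1=k(p-1)+l$ with $0\le l<p-1$. Then $k+l\le n$. By von Staudt's theorem, the coefficient of $(x_1\cdots x_k)^{p-1}x_{k+1}\cdots x_{k+l}$ has $p$-adic valuation $-k$. ∎

Following Elkik, expand $P$ as an integral combination of Segre monomials $s_{k_1}(V_1)\cdots s_{k_l}(V_l)$, where each $V_j$ is $E$ or $T$. Let $X$ be a closed oriented $2n$-manifold carrying $E,T$ with unitary connections. To such a monomial attach the line $I(Y)$, where
$$Y=\mathbb P(V_1)\times_X\cdots\times_X\mathbb P(V_l)$$
and the $j$-th bundle $\mathcal O(1)$, with its induced connection, is repeated $\operatorname{rk}V_j+k_j-1$ times. Let $I_P(X)$ be the corresponding tensor product of these lines.

The integral over $\mathbb P(V)$ of a power of $c_1(\mathcal O(1))$ is an invariant polynomial in the curvature of $V$. It therefore equals the Chern–Weil Segre form. We obtain:

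**(I1)** A bordism $W$ carrying $E,T$ induces an isometry $I_P(W)$, and gluing corresponds to composition. Suppose both ends of $W$ are $X$, and the closed manifold $\widehat W$ obtained by gluing them bounds $V$, with $E,T$ extended. Then $I_P(W)=e(\int_VP(E,T))$.

**(I2)** For a fibre bundle $X\to S$, the lines $I_P$ form a line bundle with Chern form $\int_{X/S}P(E,T)$. Its transport along $\gamma$ is $I_P(\gamma^*X)$.

For a family, put $\langle P(E)\rangle=I_P$ with $T=T_{X/S}$. By Lemma 2.2, this is Elkik's bundle when the family is projective. The map $\Pi^P$ of the introduction is $I_P([0,1]\times X)$.

## 3. Determinant lines of non-self-adjoint Dirac operators

We identify determinant lines up to sign. The signs disappear in $N$-th powers. We scale the Riemannian metric so that $\bar\partial+\bar\partial^*$ is the spin$^c$ Dirac operator. The normalization of the volume form affects the Quillen metric only by a constant to the power $\chi(E)$; we use that of [GS].

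### 3.1 The complexified Bismut–Freed bundle

Let $X\to S$ be a family, and let $\alpha\in A^{0,1}(X,\operatorname{End}E)$ be arbitrary. Over $\mathbb C^2\times X$ consider
$$\boldsymbol\nabla=\nabla^h+z\alpha-w\alpha^*.$$
This connection is unitary along $w=\bar z$. Let $\mathcal H=\mathcal H^+\oplus\mathcal H^-$ be the bundle of fibrewise $E$-valued $(0,*)$-forms, graded by parity. The fibrewise Dirac operator is
$$D_{z,w}=d_z+(d_{\bar w})^*,\qquad d_z=\bar\partial+z\alpha.$$
Thus $D_{z,w}^*=D_{\bar w,\bar z}$. Let $\nabla^{\mathcal H}$ be the connection on $\mathcal H$ induced by $\boldsymbol\nabla$, including the half-divergence correction of [BF].

The operator $D^2$ has scalar positive principal symbol. By Seeley's theory [Se], as used in [CM], it has finitely many eigenvalues in each left half-plane. For a differential operator $A$, the trace $\operatorname{Tr}(A(D^2)^{-s}_{>a})$ continues meromorphically in $s$. The spectral projections, these traces and the zeta determinants depend smoothly on parameters, and holomorphically on $(z,w)$.

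Let $p_a$ be the spectral projection of $D^2$ for real part less than $a$. Write $K_a$ for its image, and put $\mathcal L_a=\det K_a^+\otimes(\det K_a^-)^{-1}$. For $a<a'$, write $K_{a'}=K_a\oplus K_{aa'}$. Glue $\mathcal L_a$ to $\mathcal L_{a'}$ by tensoring with $v\otimes(Dv)^{-1}$, where $0\ne v\in\det K^+_{aa'}$. This gives a line bundle $\mathcal L$ on $\mathbb C^2\times S$.

Let $\nabla^a$ be the connection on $\mathcal L_a$ induced by $p_a\nabla^{\mathcal H}$. Put
$$\nabla^{\mathcal L}=\nabla^a-\omega_a,\qquad\omega_a=\operatorname*{f.p.}_{s=0}\operatorname{Tr}_{\mathcal H^+}\big((D^2)_{>a}^{-s-1}D\,[\nabla^{\mathcal H},D]\big).\tag{6}$$
The $L^2$ product pairs $K_a(z,w)$ perfectly with $K_a(\bar w,\bar z)$. Define a sesquilinear pairing of $\mathcal L_{z,w}$ with $\mathcal L_{\bar w,\bar z}$ by
$$Q=(\,,)_{L^2}\cdot\det{}_\zeta\big(D^2_{z,w}|\mathcal H^+_{>a}\big)^{-1}.\tag{7}$$

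Both definitions respect the gluing. Indeed, $v\otimes(Dv)^{-1}$ has connection form $-\operatorname{Tr}_{K^+_{aa'}}(D^{-1}[\nabla^{\mathcal H},D])$, and it pairs with its counterpart at $(\bar w,\bar z)$ to give $\det(D^2|K^+_{aa'})^{-1}$.

On $w=\bar z$, formulas (6) and (7) are the Bismut–Freed connection and metric [BF, Fr]. They make sense for any smooth family of twisted spin$^c$ Dirac operators. Bismut and Freed prove that the connection is unitary and that its Chern form is the degree-two part of the integrated index form.

**Proposition 3.1.** *On $\mathbb C^2\times S$, the pairing $Q$ is parallel and*
$$c_1(\mathcal L)=\frac1N\int_{X/S}P(\boldsymbol\nabla,T_{X/S}).$$

*Proof.* Consider $\nabla Q$, and the difference of the two sides of the formula. These forms involve only $dz$, $dw$ and differentials on $S$, and their coefficients are holomorphic in $(z,w)$. By [BF], their pullbacks to $w=\bar z$ vanish. Since $dz$ and $d\bar z$ are independent, all coefficients vanish on this maximal totally real locus. Hence they vanish everywhere. ∎

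### 3.2 When only half of the operator is a differential

Work on one fibre. Suppose $D=d+\delta$, where $d$ is the Dolbeault operator of a holomorphic bundle $E$ and $\delta$ has degree $-1$. We do **not** assume $\delta^2=0$.

Put $\Box=d\delta+\delta d$, so that $D^2=\Box+\delta^2$. Thus $D^2$ preserves the increasing filtration by degree, with associated graded operator $\Box$. The two operators have the same spectrum. The resolvent, spectral projections and complex powers of $D^2$ are filtered, and their graded parts are those of $\Box$. In particular, $\operatorname{gr}K_a$ is the spectral subspace $C_a$ of $\Box$.

The operator $\Box$ commutes with $d$ and acts by zero on cohomology. So the complementary spectral subcomplex is acyclic, and $(C_a,d)$ computes $H^*(X,E)$. This gives an isomorphism $\kappa_a:\lambda(E)\to\det C_a=\mathcal L_a$. Put
$$b_q=\prod_{k<q}\det{}_\zeta(\Box^k_{>a})^{(-1)^{q-1-k}},\qquad\beta_a=\prod_{q\text{ even}}b_q,\qquad J=\beta_a\kappa_a.$$
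The number $b_q$ is the regularized determinant of $\Box_{>a}$ on exact $q$-forms, and $\det_\zeta\Box^q_{>a}=b_qb_{q+1}$.

**Lemma 3.2.**

(a) *The map $J:\lambda(E)\to\mathcal L$ does not depend on $a$.*

(b) *If $\delta$ varies with a parameter $t$ while $d$ is fixed, and $\nabla^{\mathcal H}=\partial_t$, then $J$ is parallel.*

(c) *In the setting of Theorem D, take $J\sigma\in\mathcal L_{0,1}$ and $J\sigma'\in\mathcal L_{1,0}$. Then $Q(J\sigma,J\sigma')=\pm\tau_b(\sigma,\sigma')$.*

*Proof.* (a) Split the filtration of $K_{aa'}$, respecting parity. This identifies it with an acyclic complex $C$, on which
$$D=d+\delta_1+\delta_3+\cdots,\qquad\deg\delta_k=-k,\qquad d\delta_1+\delta_1d=\Box.$$
Write $C^q=B^q\oplus G^q$ with $B^q=dC^{q-1}$. Give $G^q$ and $B^{q+1}$ weight $q$. Then $D$ does not increase weight.

On even forms, the weight-preserving part of $D$ consists of $d:G^q\to B^{q+1}$ and the component $B^q\to G^{q-1}$ of $\delta_1$. The latter, followed by $d$, equals $\Box|_{B^q}$. By triangularity, $v\otimes(Dv)^{-1}$ is the canonical element of $\det C$ divided by
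$$\prod_{q\text{ even}}\det(\Box|B^q)=\beta_a/\beta_{a'}.$$
So the gluing sends $\beta_a\kappa_a$ to $\beta_{a'}\kappa_{a'}$.

(b) The connection $p_a\partial_t$ on $K_a$ is filtered. Its graded part is the projected connection on $C_a$, which commutes with $d$. If $u(t)$ is a parallel cocycle in $C_a$, then $\dot u$ is a cocycle in the acyclic complement, so it is exact. Thus the induced connection on cohomology is trivial, and $\kappa_a$ is $\nabla^a$-parallel.

It remains to show that $\omega_a(\partial_t)=\partial_t\log\beta_a$. Put
$$x_q=\operatorname*{f.p.}_{s=0}\operatorname{Tr}\big((\Box^q_{>a})^{-s-1}d\dot\delta\big),\qquad x_0=0.$$
In (6), $D\dot D=d\dot\delta+\delta\dot\delta$. Operators that strictly lower degree have trace zero, so $\omega_a(\partial_t)=\sum_{q\text{ even}}x_q$.

On the other hand, $\dot\Box=d\dot\delta+\dot\delta d$. Since $d$ commutes with $\Box$, cyclicity of the trace gives
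$$\partial_t\log\det{}_\zeta\Box^q_{>a}=x_q+x_{q+1}.$$
Hence $\partial_t\log b_q=x_q$, as required.

(c) At $(0,1)$ and $(1,0)$ we have $\delta^2=0$, so $K_a=C_a$. The two Laplacians are adjoint, so the two factors $\beta_a$ are complex conjugate. Therefore $Q(J\sigma,J\sigma')$ equals $(\sigma,\sigma')_a$ times
$$\beta_a^2\prod_{q\text{ even}}(b_qb_{q+1})^{-1}=\prod_qb_q^{(-1)^q}=\prod_q\det{}_\zeta(\Box^q_{>a})^{(-1)^qq}.$$
This is (2). ∎

In the self-adjoint case, $J$ is an isometry by (c). Taking $a$ small shows that it is a positive multiple of the Hodge identification. It is therefore the comparison map of Bismut, Gillet and Soulé. They prove that, in a family, it is smooth and identifies the Chern connection of the Quillen metric with the Bismut–Freed connection [BGS, III, §§1 and 3]. From now on we identify these lines by $J$.

**Lemma 3.3.** *Along a path of Kähler metrics on $X$ and Hermitian metrics on $E$, the Bismut–Freed transport is a positive multiple of the identity of $\lambda(E)$.*

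*Proof.* Here $d$ is fixed and $\nabla^{\mathcal H}=\partial_t+\mu$, with $\mu$ a self-adjoint endomorphism of degree zero. Without $\mu$, the map $J$ is parallel by Lemma 3.2(b). Including $\mu$ adds to the connection form the real quantity
$$\operatorname{Str}(\mu p_a)+\operatorname*{f.p.}_{s=0}\operatorname{Str}\big(\mu(D^2)^{-s}_{>a}\big).\qquad∎$$

## 4. Construction of $\Phi$

A *datum* $x$ is a compact Kähler $n$-fold $X$ with a Hermitian holomorphic bundle $E$ of rank $r$. A *bordism* $W:x\to x'$ consists of:

* a compact oriented Riemannian $(2n+1)$-manifold with $\partial W=X'\sqcup(-X)$;
* Hermitian bundles $E,T$ of ranks $r,n$, with unitary connections;
* an oriented isometry $\rho:\mathbb R^{2k-1}\oplus TW\to\mathbb C^k\oplus T$, up to stabilization.

Near the boundary these are the product data defined by $x$ and $x'$. There $T$ is the holomorphic tangent bundle, and $\rho$ identifies $\mathbb R^{2k-1}\oplus\mathbb R\partial_t$ with $\mathbb C^k$.

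We use the theorem of Milnor and Novikov in the following form [St]. If $B$ is a finite product of spaces $BU(k)$, then $\Omega^U_{\rm odd}(B)=0$, and $\Omega^U_{\rm even}(B)$ is detected by Chern numbers.

**Lemma 4.1.** *There is a bordism $x\to x'$ if and only if $x$ and $x'$ have the same Chern numbers.*

*Proof.* Necessity is Stokes' theorem. Conversely, take a stably complex bordism $W$ carrying $E$. Its stable tangent bundle has some rank $n+k$, and has a given $k$-frame on the boundary. The Stiefel manifold $V_k(\mathbb C^{n+k})$ is $2n$-connected, so this frame extends over $W$. Let $T$ be its complement. Then extend the metrics and connections. ∎

The map $\rho$ gives $W$ a spin$^c$ structure with determinant line $\det T$. Dai and Freed attach to its $E$-twisted Dirac operator an isometry $\mathrm{DF}(W):\lambda(x)\to\lambda(x')$. Up to sign, it has these properties [DF, Proposition 2.15, Theorem 2.20 and §5].

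1. Gluing corresponds to composition, and product cylinders give the identity.
2. If $x=x'$, then $\mathrm{DF}(W)=e(\xi(\widehat W))$, where $\xi$ is the reduced eta invariant.
3. Let $\gamma$ be a path in the base of a smooth family of Dirac operators. Give $W_\gamma=\gamma^*X$ the metric $dt^2/\varepsilon^2\oplus g$. As $\varepsilon\to0$, $\mathrm{DF}(W_\gamma)$ tends to the Bismut–Freed transport.

Using $\rho$, compare the Levi-Civita connection with the connection of $T$. Let $\widetilde A$ be the Chern–Simons form with $d\widetilde A=\hat A(T)-\hat A(TW)$. Put
$$\lambda(W)=e\Big(\int_W\widetilde A\,\exp(c_1(T)/2)\,\mathrm{ch}(E)\Big)\,\mathrm{DF}(W).$$
This isometry still satisfies property 1.

It also satisfies property 3, when $T$ is the vertical tangent bundle and $\rho$ is the evident isometry. Indeed, the two connections then differ by the second fundamental form of the fibres, which is $O(\varepsilon)$.

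We use property 3 for paths in a family, paths of metrics, and paths of unitary connections on $E$. In all three cases the vertical Levi-Civita connection is complex linear. For a family it is the Chern connection [BGS, II, §1].

**Proposition 4.2.** *For every bordism $W:x\to x$, we have $\lambda(W)^N=I_P(W)$.*

*Proof.* Since $\Omega^U_{2n+1}(BU(r)\times BU(n))=0$, the manifold $\widehat W$ bounds a stably complex manifold $V$ over which $E$ and $T$ extend. Let $T_V$ be the stable complex tangent bundle of $V$. It restricts to $\mathbb C^k\oplus T$ on the boundary. Extend all metrics and connections.

The Atiyah–Patodi–Singer theorem [APS] gives
$$\xi(\widehat W)\equiv\int_V\hat A(TV)\exp(c_1(T_V)/2)\,\mathrm{ch}(E)\pmod{\mathbb Z}.$$
By Stokes, the correction term replaces the Levi-Civita form $\hat A(TV)$ by $\hat A(T_V)$. Since $\hat A\exp(c_1/2)=\mathrm{Td}$, we get
$$\lambda(W)^N=e\Big(\int_VP(E,T_V)\Big).$$
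By (I1), $I_P(W)=e(\int_VP(E,T))$.

The bundles $T_V$ and $\mathbb C^k\oplus T$ agree, with their connections, on $\partial V$. They therefore glue to a bundle on the double $V\cup(-V)$. The difference of the two integrals is the value of $P$ on this closed oriented manifold. It is an integer by Lemma 2.3. ∎

**Theorem 4.3.** *There are isometries $\Phi_x:\lambda(x)^N\to I_P(x)$ such that*
$$\Phi_{x'}\circ\lambda(W)^N=I_P(W)\circ\Phi_x\tag{8}$$
*for every bordism $W:x\to x'$. They are unique up to a phase depending only on the Chern numbers.*

*Proof.* A bordism $W$ acts on the lines $\operatorname{Hom}(\lambda^N,I_P)$ by
$$\Theta(W)\phi=I_P(W)\circ\phi\circ\lambda(W)^{-N}.$$
This action respects composition. By Proposition 4.2, it is trivial for bordisms from a datum to itself.

Given $W_1,W_2:x\to x'$, Lemma 4.1 provides $W':x'\to x$. Then $\Theta(W_1)=\Theta(W')^{-1}=\Theta(W_2)$. So we may choose $\Phi$ for one datum with each set of Chern numbers and transport it to all the others. This proves existence and uniqueness. ∎

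**Proof of Theorem A.** Define $\Phi$ fibre by fibre. It commutes with base change by construction. Applying (8) to mapping cylinders shows that it commutes with isomorphisms.

Apply (8) to $W_\gamma$ and let $\varepsilon\to0$. By property 3 and (I2), $\Phi$ commutes with parallel transport along every path in $S$. It is therefore smooth and parallel for the two Chern connections, hence holomorphic.

Now fix a projective $X$ and two choices of metrics, giving $\Phi_0$ and $\Phi_1$. Join the metrics by a path. The transport on $\lambda(E)$ is a positive scalar by Lemma 3.3. So is the transport on $\langle P(E)\rangle$. To see this, apply Lemma 2.2 to the constant family over $\mathbb C$, with metrics depending only on the real part of the parameter; the Chern connection form is real along the real axis. Hence $\Phi_1/\Phi_0>0$.

Next, interpolate the metrics on $E$ and $TX$ over $\mathbb P^1\times X$, with the given values at $0$ and $\infty$. By (I2) and Poincaré–Lelong, the logarithms of the two squared norms on $\langle P(E)\rangle$ differ by the Bott–Chern integral
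$$\int_{\mathbb P^1\times X}\log|\zeta|^2\,P(E,TX).$$
The anomaly formula [BGS, III, §1] gives the same difference for $\lambda(E)^N$. Thus $|\Phi_1/\Phi_0|=1$, and so $\Phi_1=\Phi_0$. ∎

## 5. Connections and torsion

**Proof of Theorem C.** Take $\alpha=-\theta^*$ in Section 3. Along $z=0$ we have $\boldsymbol\nabla=\nabla^h+w\theta$, and $d_0=\bar\partial$ is integrable. By Lemma 3.2(b), the map $J$ at $(0,w)$ is obtained from $J$ at $(0,0)$ by parallel transport. It is therefore a smooth isomorphism from the pullback of $\lambda(E)$ to $\mathcal L|_{z=0}$.

Define $\nabla^{\rm sp}$ as the pullback by $J$ of the connection (6) at $(z,w)=(0,1)$. It depends only on $\nabla^E$ and the Kähler form. For $\theta=0$ it is the Chern connection of the Quillen metric.

In a frame pulled back from $S$, the connection form of $\mathcal L|_{z=0}$ has no $dw$ term. Its $w$-derivative is therefore the contraction of the curvature with $\partial_w$. Proposition 3.1 gives
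$$\nabla^{\rm sp}=\nabla^{\rm Chern}-\frac{2\pi i}{N}\int_{X/S}\widetilde P(\nabla^h,\nabla^E).$$
Since $\Phi$ preserves the Chern connections, comparison with (1) proves that it is flat. The statement for $\Psi$ follows from Theorem B, proved below. ∎

**Flat relative connections.** A compatible flat connection along the fibres extends to some $\nabla^E$ by a partition of unity. The resulting connections depend on the extension only through $\det E$.

Indeed, let $\nabla_0,\nabla_1$ be two extensions. Apply Stokes on the triangle with vertices $\nabla^h,\nabla_0,\nabla_1$. The exact error term comes from a $2n$-form of holomorphic degree at least $n+1$, whose fibre integral vanishes. Also, $\nabla_1-\nabla_0$ and the curvatures along the segment between them vanish on the fibres. Hence
$$\nabla_1^{\rm int}-\nabla_0^{\rm int}=N\int_{X/S}\operatorname{tr}(\nabla_1-\nabla_0)\wedge\mathrm{Td}_n(T_{X/S}).$$

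**Proof of Theorem D.** Take $S$ to be a point and $\alpha=\bar\partial_F-\bar\partial_E$. Both $d_0$ and $d_1$ are integrable.

By Lemma 3.2(b), $J\sigma\in\mathcal L_{0,1}$ is the transport of $\sigma\in\mathcal L_{0,0}$ along $z=0$. Likewise, $J\sigma'\in\mathcal L_{1,0}$ is carried along $z=1$ to $\sigma'\in\mathcal L_{1,1}=\lambda(F)$.

By Proposition 3.1, the pairing $Q$ of $\mathcal L_{t,1}$ with $\mathcal L_{1,t}$ is parallel for $0\le t\le1$. Lemma 3.2(c) now gives
$$\tau_b(\sigma,\sigma')=\pm(\Pi'\sigma,\sigma')_{\rm Quillen},$$
where $\Pi'$ is the transport along the broken path $(0,0)\to(0,1)\to(1,1)$. The holonomy around $\partial\Delta$ is
$$\Pi'^{-1}\Pi^\lambda=e\Big(\int_\Delta c_1(\mathcal L)\Big)=e(\mathcal A).$$
This proves (3).

The diagonal path of unitary connections makes $[0,1]\times X$ a bordism from $(X,E)$ to $(X,F)$. By (8) and property 3, $\Phi\circ(\Pi^\lambda)^N=\Pi^P\circ\Phi$. Raise (3) to the $N$-th power and use that $\Phi$ is an isometry. This gives (4). ∎

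For projective $X$, formula (4) also shows that $\iota_b$ does not depend on the auxiliary metric $h$.

## 6. Comparison with the algebraic isomorphism

We use two facts about the Eriksson–Freixas theory.

* The isomorphism $\Psi$ is defined for all flat surjective projective local complete intersection morphisms, and commutes with base change [EF2, Theorem A].
* Intersection bundles have mutually compatible Whitney and birational invariance isomorphisms [EF1, §1.4].

The two asymptotic results used below were combined in a similar way by Biswas and Schumacher [BS].

**Proof of Theorem B.** *Step 1: the base is a smooth connected curve.* Compactify to a morphism $\bar X\to\bar S$ of smooth projective varieties. After blowing up outside $X$, the bundle $E$ extends to $\bar X$. By Theorem A, we may use metrics that are smooth on $\bar X$.

Let $\nu:\tilde X\to\bar X$ principalize the Jacobian ideal, and let $H'$ be the pullback of $T\bar S$ to $\tilde X$. There is an exact sequence of vector bundles
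$$0\to U\to\nu^*T\bar X\to H\to0,\qquad H=H'(-Z),$$
where $Z$ is an effective divisor over $\bar S\setminus S$. The bundle $U$ extends $T_{X/S}$ with its metric. For $p\in\bar S\setminus S$, let $Z_p$ be the part of $Z$ over $p$, and put
$$a_p=\int_{Z_p}\mathrm{ch}(E)\,\mathrm{Td}(U)\,\frac{\mathrm{Td}(H)-1}{c_1(H)}.$$
Extend the source of $\Phi$ over $\bar S$ by $\lambda_{\bar X/\bar S}(E)^N$, and its target by $\langle P(E,U)\rangle_{\tilde X/\bar S}$.

Let $t$ be a coordinate at $p$, and let $\sigma$ be a local generator of $\lambda_{\bar X/\bar S}(E)$. Yoshikawa [Yo, Theorem 1.1] proves
$$\log\|\sigma\|^2_{\rm Quillen}=a_p\log|t|^2+O(1).$$
Moriwaki [Mo] proves that Deligne's metric is continuous in flat projective families. So the metric on the target extends continuously over $p$. Since $\Phi$ is a holomorphic isometry, it is meromorphic at $p$, of order $Na_p$.

The isomorphism $\Psi$ extends over $\bar S$. By birational invariance and the Whitney isomorphism, its target there is
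$$\big\langle\mathrm{ch}(E)\,\mathrm{Td}(U)\,\mathrm{Td}(H)\,\mathrm{Td}(H')^{-1}\big\rangle_{\tilde X/\bar S}.$$
Over $S$, this is identified with $\langle\mathrm{ch}(E)\mathrm{Td}(U)\rangle$ through the inclusion $H\to H'$. We compute the order of that identification at $p$.

Replacing one entry $H$ of a Deligne pairing by $H'$ has order equal to the intersection number of $Z_p$ with the other entries. Since $H'$ is trivial on $Z_p$, the map
$$\langle\Gamma\,c_1(H)^k\rangle\to\langle\Gamma\,c_1(H')^k\rangle$$
has order $\int_{Z_p}\Gamma\,c_1(H)^{k-1}$ for any Chern polynomial $\Gamma$ and $k\ge1$. Summing over the terms of $\mathrm{Td}(H)$ gives $a_p$.

So $\Psi^N$ also has order $Na_p$. A power of $\Psi^N/\Phi$ is thus a meromorphic function on $\bar S$ without zeros or poles. It is constant.

*Step 2: a general base.* Represent $\Psi^{Nk}$ by an isomorphism of line bundles $\Psi_k$. The function $c_k=\Psi_k/\Phi^k$ is defined pointwise on $S(\mathbb C)$. By Step 1, applied to normalizations, it is constant on every irreducible curve. Hence it is locally constant.

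So $\Phi$ is a set-theoretic section of the finite étale cover of $k$-th roots of $\Psi_k/c_k$. By Theorem A, its pullback to a resolution of $S_{\rm red}$ is continuous. A resolution is proper and surjective, so the section itself is continuous. A continuous section of a finite étale cover is algebraic, and it extends uniquely over nilpotents. Thus $\Phi$ is algebraic.

Finally, $c=c_k^{1/k}\in\mathbb C^\times\otimes\mathbb Q$ depends only on the fibre. Choose once and for all a lift $\tilde c\in\mathbb C^\times$ of each element of $\mathbb C^\times\otimes\mathbb Q$. Then $\tilde c\,\Phi$ represents $\Psi^N$ and commutes with base change. ∎

**Corollary 6.1.** *Let $X$ be projective, and let $b$ come from a flat connection on $E$. Then (4) holds with $\tilde c\,\Phi$ in place of $\Phi$, up to the positive constant $|c|^2$ that occurs in the Hermitian case.*

*Proof.* Here $F$ underlies the conjugate dual local system. Every local system deforms to a complex variation of Hodge structure [Si1], and such a variation is isomorphic to its conjugate dual. So the two local systems lie in one connected component of the representation variety. That variety is homeomorphic to the de Rham representation scheme, which carries an algebraic universal bundle [Si2]. Hence $c(X,E)=c(X,F)$ by Theorem B. ∎

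## 7. Proof of Theorem E

Write $\Phi(\sigma^N)=Au$ and $\Phi(\sigma'^N)=Bv$. By Theorem A,
$$|A|=\|\sigma\|^N/\|u\|,\qquad|B|=\|\sigma'\|^N/\|v\|.$$
By Theorem D, for every pairing $b$,
$$\tau_b(\sigma,\sigma')^N=A\bar B\,\iota_b(u,v).\tag{9}$$

Let $b^\dagger$ be the transform of $b$ under complex conjugation of $X$. Replacing $b$ by $b^\dagger$ conjugates the left side of (9), by definition (2).

It also conjugates $\iota_b(u,v)$. Conjugation multiplies the orientation of a complex $m$-fold by $(-1)^m$. It sends a Chern–Weil form of degree $2m+2$, or its transgression, to $(-1)^{m+1}$ times its conjugate. So each integral $y$ in the definition of $\iota_b$ becomes $-\bar y$, and $e(-\bar y)=\overline{e(y)}$.

Since $A$ and $B$ do not depend on $b$, the number $A\bar B$ is real. Taking logarithms in (9) gives, modulo $\pi i\mathbb Z$,
$$N\deg^\sharp\lambda\equiv-N\log\|\sigma\|-N\log\|\sigma'\|-\log\frac{\iota_b(u,v)}{\|u\|\,\|v\|}.$$
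The theorem of Gillet and Soulé [GS, Theorem 7] states that
$$-N\log\|\sigma\|=\widehat P(\mathcal E)-\frac N2\int_X\mathrm{ch}(E)\,\mathrm{Td}(TX)\,R(TX).$$
The same holds for $\mathcal F$. Since $E$ and $F$ are smoothly isomorphic, they have the same Chern character. Substituting the two formulas proves the theorem. ∎
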